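# Statistical Inference on Noisy Matrix Completion with Growing Rank and Weak Signals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient confidence intervals for the entries of a partially observed low-rank matrix have so far required the sample size and the signal strength to exceed their natural thresholds by powers of the rank and the condition number. We remove these factors. Consider a $\mu$-incoherent $n\times n$ matrix of rank $r$ with smallest nonzero singular value $\lambda_r$, sampled at rate $p$ with noise level $\sigma$. We construct a polynomial-time estimator that is asymptotically normal, with the Cramér–Rao variance, at entries with leverage of order $\mu r/n$. It requires only that $np\gtrsim\mu r\log n+\log^4n$ and that $\lambda_r/(\sigma\sqrt{n/p})$ diverges, however slowly. The first condition matches the threshold for noiseless recovery once $\mu r\ge\log^3n$, and we prove that the second cannot be dropped. The results extend to general linear forms. The proof combines an expansion of logarithmic order and a bias correction by imaginary noise, with a Lagrange-adjusted Hessian in one step.

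**Keywords:** matrix completion; efficient inference; bias correction.

## 1. Introduction

Partially observed matrices arise in recommender systems, economic panels and sensor networks. In the standard model one observes
$$Y_{ij}=M_{ij}+E_{ij},\qquad (i,j)\in\Omega, \tag{1}$$
where $M$ is a $\mu$-incoherent $n\times n$ matrix with nonzero singular values $\lambda_1\ge\dots\ge\lambda_r$, the errors have variance $\sigma^2$, and each position belongs to $\Omega$ with probability $p$. Write $\kappa=\lambda_1/\lambda_r$. The difficulty of the problem is governed by the number $np$ of observations per row and by the signal-to-noise ratio
$$\mathsf S=\frac{\lambda_r}{\sigma\sqrt{n/p}}.$$

Without noise, recovery requires $np\gtrsim\mu r\log n$ (Candès and Tao, 2010). Hariri (2026) and Yan et al. (2026) recently showed that this order suffices, sharpening Ding and Chen (2020). With noise, Candès and Plan (2010) and Chen et al. (2020) gave error bounds for convex relaxation.

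The conditions known for inference are much stronger. Chen et al. (2019, Theorem 2) proved that a debiased estimator of $M_{ij}$ is asymptotically normal and efficient under Gaussian noise when
$$np\gtrsim\kappa^8\mu^3r^3\log^3n,\qquad \mathsf S\gtrsim\kappa^4\sqrt{\mu r}\,\log n. \tag{2}$$
Xia and Yuan (2021) treated linear forms. They need an initial estimator with entrywise error $o(\sigma)$, and their signal condition also grows with $r$ and $\kappa$. Later work allows heterogeneous noise or sampling (Farias et al., 2022; Chernozhukov et al., 2023) and nonlinear links (Huang and Gu, 2026). To our knowledge, it has remained open whether efficient inference is possible at the sample size of noiseless recovery, and how large $\mathsf S$ must be.

One step of our proof (Lemma A.4) uses a device from the work of Li et al. (2023) on latent space network models. They repair a Hessian that is singular for lack of identifiability by adding a Lagrange-type penalty, following Aitchison and Silvey (1958). They then expand the first-order condition and obtain oracle variances. Their latent dimension is fixed. When $r$ grows almost as fast as $np$, two new difficulties appear. Deterministic bounds on the off-diagonal part of the Hessian require $np\gtrsim r^2$, and the remainder of the expansion can have a mean that exceeds the standard error.

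Our contributions are as follows.

1. We construct an estimator for which (2) can be replaced by
$$np\gtrsim\mu r\log n+\log^2n,\qquad \mathsf S\to\infty.$$
This holds for symmetric sub-exponential noise, and for asymmetric noise with $\log^4n$ in place of $\log^2n$. The condition number is unrestricted, and $r$ may be of order $n/\log n$.

2. We prove joint asymptotic normality for linear forms, with consistent variance estimators. The rank is unknown, and $\sigma$ need only be known up to a constant factor.

3. We show that no estimator has the efficient limit distribution uniformly when $\mathsf S$ stays bounded.

Section 2 presents the estimator and its distribution theory. Section 3 gives the lower bound, and Section 4 discusses limitations. All proofs are in the Supplementary Material below.

## 2. Efficient Inference

### 2.1 Problem Setup

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the spectral, Frobenius and nuclear norms, and $\|A\|_1=\sum_{ij}|A_{ij}|$. The map $\mathcal P_\Omega$ sets the entries outside $\Omega$ to zero. Let $U,V\in\mathbb R^{n\times r}$ contain the singular vectors of $M$, with rows $U_i,V_j$. The projection onto the tangent space of the rank-$r$ matrices at $M$ is
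$$\mathcal PA=A-(I-UU^\top)A(I-VV^\top).$$

The estimator uses a pilot value $\bar\sigma$ and an independently generated matrix $\Xi$ of i.i.d. uniform signs. Put $N=2n$, $L=\lceil\log N\rceil$, $J=L+1$ and $\tau_0=C_1\bar\sigma\sqrt{n/p}$.

*Step 1.* On the grid $\tau=\tau_0(1+a/J)$, $s=\bar\sigma b/J$, with $a,b\in\{0,\dots,J\}$, let $Z(\tau,s)$ minimize
$$\frac1{2p}\|\mathcal P_\Omega(Y+s\Xi-Z)\|_F^2+\tau\|Z\|_* \tag{3}$$
up to an additive error $n^{-50}\tau_0^2$.

*Step 2.* Let $\widetilde Z(\tau,s)$ be the polynomial of degree at most $J$ in each variable that interpolates these matrices. For complex $s$, put
$$\psi(s)=\frac1{|\Omega|}\sum_{(i,j)\in\Omega}\{Y_{ij}+s\Xi_{ij}-\widetilde Z_{ij}(0,s)\}^2 .$$

*Step 3.* With $\mathrm i=\sqrt{-1}$, let $\hat\sigma$ be the smallest $u\in[0,2\bar\sigma]$ such that $\operatorname{Re}\psi(\mathrm iu)=0$, or $\bar\sigma$ if there is none. Define
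$$\widehat M=\operatorname{Re}\widetilde Z(0,\mathrm i\hat\sigma).$$

Finally, define $\widehat{\mathcal P}$ like $\mathcal P$, using the singular vectors of $Z(\tau_0,0)$ whose singular values exceed $\tau_0$. The procedure solves $O(\log^2n)$ convex programs to inverse-polynomial accuracy.

### 2.2 Assumptions

All quantities except the constant $K\ge1$ may depend on $n$. The constant $C_0$ below is a sufficiently large absolute constant, and $C_1$ is a sufficiently large constant depending only on $K$.

**I.** The indicators $\delta_{ij}=1\{(i,j)\in\Omega\}$ are i.i.d. Bernoulli$(p)$ and independent of $E$.

**II.** The $E_{ij}$ are i.i.d. with mean zero, variance $\sigma^2>0$, and $\mathbb E|E_{ij}|^k\le k!(K\sigma)^k$ for all $k\ge1$. The pilot value is nonrandom and satisfies $\sigma\le\bar\sigma\le K\sigma$.

**III.** For all $i,j$, we have $\|U_i\|^2,\|V_j\|^2\le\nu:=\mu r/n$. Moreover $np\ge C_0(\mu r\log n+\log^4n)$. If the noise is symmetric, $\log^4n$ may be replaced by $\log^2n$.

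**IV.** $\mathsf S\to\infty$.

Assumptions I and II describe the usual sampling model with sub-exponential noise. Assumption III is standard incoherence, with no further condition on the entries of $UV^\top$. It implies $\nu/p\to0$. Assumption IV involves only the smallest singular value.

### 2.3 Theoretical Analysis

We first outline the argument. Write a tangent perturbation as $xV^\top+Uy^\top$. The leading part of the least squares Hessian vanishes on the $r^2$-dimensional space of pairs $(x,y)=(UD,-VD^\top)$. As in Li et al. (2023), we add a penalty that removes these directions:
$$p^{-1}\|\mathcal P_\Omega(xV^\top+Uy^\top)\|_F^2+\tfrac12\|U^\top x-y^\top V\|_F^2. \tag{4}$$
The expectation of this form is $\|x\|_F^2+\|y\|_F^2+\frac12\|U^\top x+y^\top V\|_F^2$. Its eigenvalues are 1 and 2, whatever the value of $\kappa$.

We need to invert (4) at the *estimated* singular vectors, which depend on $\Omega$. To do so, we expand both the first-order condition and the inverse of the adjusted Hessian to order $L$. A single moment inequality controls all the terms. It follows that the solution of (3) agrees with a polynomial in $(\tau,s)$ so closely that it can be extrapolated.

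Extrapolation to $\tau=0$ removes the shrinkage, but a nonlinear bias remains. As a heuristic illustration, take $p=1$ and equal singular values. The formulas of Benaych-Georges and Nadakuditi (2012) suggest that the truncated SVD multiplies $M$ by $1-\mathsf S^{-4}$ on average. This can amount to $\sqrt{\mu r}/\mathsf S^3$ standard errors.

Extrapolation to $s=\mathrm i\sigma$ deals with this bias. The new noise $E_{ij}+\mathrm i\sigma\Xi_{ij}$ has a square with mean zero, which cancels the dominant part of the bias at every order. The added noise enters the linear term only through its imaginary part, so no efficiency is lost. Simulation-extrapolation and imaginary noise come from the literature on measurement error (Stefanski, 1989; Cook and Stefanski, 1994; Novick and Stefanski, 2002).

Put $\epsilon_n=\mathsf S^{-1}+n^{-10}$.

**Theorem 2.1 (Linear Representation).** *Under Assumptions I–IV, for any nonrandom real matrices $A=A_n$,*
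$$\langle A,\widehat M-M\rangle=\frac1p\langle\mathcal PA,\mathcal P_\Omega E\rangle+\frac{\sigma}{\sqrt p}\,O_p\Big(\sqrt{\nu/p}\,\|\mathcal PA\|_F+\epsilon_n\sqrt\nu\,\|A\|_1\Big).$$
*Moreover, $\hat\sigma/\sigma\overset p\to1$ and $\|(\widehat{\mathcal P}-\mathcal P)A\|_F=O_p(\epsilon_n\sqrt\nu\,\|A\|_1)$.*

For a fixed number of nonrandom matrices $A_1,\dots,A_k$, define $\Sigma_{ab}=\langle\mathcal PA_a,\mathcal PA_b\rangle$ and $\widehat\Sigma_{ab}=\langle\widehat{\mathcal P}A_a,\widehat{\mathcal P}A_b\rangle$.

**Theorem 2.2 (Joint Asymptotic Distribution).** *Suppose that Assumptions I–IV hold, that $\Sigma$ is nonsingular, and that $\epsilon_n^2\nu\max_a\|A_a\|_1^2=o(\lambda_{\min}(\Sigma))$. Then*
$$\frac{\sqrt p}{\hat\sigma}\,\Sigma^{-1/2}\big(\langle A_a,\widehat M-M\rangle\big)_{a\le k}\overset d\to\mathcal N(0,I_k),\qquad \Sigma^{-1/2}\widehat\Sigma\,\Sigma^{-1/2}\overset p\to I_k .$$

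For one entry, the relevant quantity is the leverage
$$\omega_{ij}=\|\mathcal P(e_ie_j^\top)\|_F^2=\|U_i\|^2+\|V_j\|^2-\|U_i\|^2\|V_j\|^2\le2\nu.$$
Let $\hat\omega_{ij}$ be its analogue for $\widehat{\mathcal P}$.

**Corollary 2.2.1 (Individual Asymptotic Distribution).** *Under Assumptions I–IV, if $\epsilon_n^2\nu=o(\omega_{ij})$, and in particular if $\omega_{ij}\gtrsim\nu$, then*
$$\frac{\widehat M_{ij}-M_{ij}}{\hat\sigma\sqrt{\hat\omega_{ij}/p}}\overset d\to\mathcal N(0,1).$$

**Remark 2.1.** Under Gaussian noise, the Fisher information in a tangent direction $H$ is $p\|H\|_F^2/\sigma^2$. Hence $\sigma^2\Sigma/p$ is the Cramér–Rao bound, even for an oracle that knows the tangent space. Chen et al. (2019) attain this variance under (2) and the leverage condition $\omega_{ij}\gtrsim\nu\,\mathsf S^{-2}\kappa^6\mu r\log^3n$. Apart from the term $n^{-10}$ in $\epsilon_n$, their conditions imply ours.

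## 3. Results for Bounded Signal-to-Noise Ratios

The next theorem shows that Assumption IV cannot be replaced by a constant lower bound on $\mathsf S$, however large. It places no computational restriction on the estimator.

**Theorem 3.1 (Necessity of a Diverging Signal).** *Suppose that Assumption I holds, $np\to\infty$, and the errors are i.i.d. $\mathcal N(0,\sigma^2)$ with $\sigma$ known. For every $S_0>0$ there is a constant $\mu$ such that no estimator $\check M_{11}$ satisfies*
$$\frac{\check M_{11}-M_{11}}{\sigma\sqrt{\omega_{11}/p}}\overset d\to\mathcal N(0,1)$$
*along every sequence of $\mu$-incoherent rank-one matrices with $\mathsf S\to S_0$ and $\omega_{11}\ge1/n$.*

**Remark 3.1.** When $\mathsf S$ is bounded, a positive fraction of the column factors cannot be learned from the other rows. The row of interest then loses a fixed fraction of its information.

## 4. Discussion

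Efficient entrywise inference is possible at the sample size of noiseless recovery, up to an additive polylogarithmic term in $np$. It requires a diverging signal-to-noise ratio, with no further price for the rank or the condition number.

Several questions remain. The factor $\log n$ is necessary for recovering the whole matrix, but we have not shown that it is necessary for one prescribed entry. The proof uses uniform sampling and identically distributed errors. Its constants are large, the extrapolation needs high numerical precision, and we have not studied finite-sample performance.

## Supplementary Material

We rescale the data so that $\tau_0=1$. Then $\sigma\asymp\bar\sigma\asymp\sqrt{p/n}$ and $\rho:=\lambda_r/2\asymp\mathsf S$. The letter $C$ denotes absolute constants, while the constants in $\asymp$, $\lesssim$ and $O_p$ may depend on $K$ and $C_1$. Throughout, $n$ is large.

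The *dilation* of a real or complex $n\times n$ matrix $X$ is the $N\times N$ matrix $\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}$. We use the same letter for both. Let $\circ$ be the entrywise product, let $B$ be the dilation of $(\delta_{ij}/p-1)$, and let $G(s)$ be the dilation of $p^{-1}\mathcal P_\Omega(E+s\Xi)$.

### A.1 A Moment Inequality

A nonrandom complex $N\times N$ matrix is *flat* if it equals $FF'^\top$, where $F$ and $F'$ have spectral norm at most 1 and rows of norm at most $\sqrt\nu$. A *noise matrix* is the dilation of $p^{-1}\mathcal P_\Omega(aE+b\Xi)$, for complex constants $|a|\le1$ and $|b|\le\bar\sigma$.

*Words* are expressions formed by the following rules.

- A flat matrix is an *open* word, and a noise matrix is a *closed* word.
- A product of two words is a word. It is open if at least one factor is open, and closed otherwise.
- If $T$ is open, then $B\circ T$ is a closed word.

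The *degree* of a word counts its occurrences of $B$ and of noise matrices. A word is *circular* if it contains a noise matrix and all its noise matrices equal $G(\mathrm i\sigma)$. Transposes and complex conjugates of words are words. A *combination of mass $w$* is an integral of words against a nonrandom complex measure of total variation at most $w$.

Put
$$\sigma_*=(K+1)\bar\sigma,\qquad \nu_\ell=\max(\nu,\ell/N),\qquad \theta=\max\Big\{\sigma_*\sqrt{N/p},\ \sqrt{12L\nu_{6L}/p}\Big\}.$$
By the choice of $C_0$ and $C_1$, we may take $\theta$ below any prescribed absolute constant. Also $Np\ge(6L)^4$, or $Np\ge(6L)^2$ in the symmetric case.

Moment expansions in matrix completion go back to Candès and Tao (2010). The first lemma is a version, for flat matrices, of the operator method of Mingo and Speicher (2012).

**Lemma A.1.** *Consider a connected multigraph with $e$ edges, $v$ vertices and all degrees even, in which each edge carries a flat matrix. One vertex is the root, and each half-edge at the root has a fixed index. The index of every other vertex ranges over a subset of $[N]$. Then the sum over these indices of the product of the edge entries has modulus at most $\nu^{e-v+1}$.*

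*Proof.* Assume $e\ge1$ and follow an Euler circuit from the root. Write the $l$th matrix, in the direction of travel, as $F_lF_l'^\top$, and let $f_l(i)^\top,f_l'(i)^\top$ be the rows of its factors. The product of the entries is
$$f_1(i_0)^\top D_1(i_1)\cdots D_{e-1}(i_{e-1})f_e'(i_e),\qquad D_l(i)=f_l'(i)f_{l+1}(i)^\top .$$
A non-root vertex that is passed once contributes $\sum_iD_l(i)$, which has norm at most 1.

For a non-root vertex passed $k\ge2$ times, introduce a tensor factor that stores its index between the first and last passages. The first passage acts as the block row $[D_l(i)]_i$, the intermediate ones as block diagonal matrices, and the last as a block column. Each is tensored with the identity on the other stored indices. Their norms are at most $\sqrt\nu$, $\nu$ and $\sqrt\nu$, respectively. For instance,
$$\sum_iD_l(i)D_l(i)^*\preceq\nu\sum_if'_l(i)f_l'(i)^*\preceq\nu I.$$
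Thus a non-root vertex of degree $2k$ contributes $\nu^{k-1}$. A root of degree $2k$ contributes $\nu^k$. The half-degrees sum to $e$. ∎

**Lemma A.2.** *Let $T_1,\dots,T_q$ be words, of which $h$ are open. Suppose that together they contain $m_B$ copies of $B$ and $m_G$ noise matrices, with $1\le\ell:=m_B+m_G\le6L$. Then, for any indices,*
$$\Big|\mathbb E\prod_{a}(T_a)_{i_aj_a}\Big|\le\nu_\ell^h(C\theta)^\ell .$$
*If $q=2$, $T_1$ is circular and $T_2=\overline{T_1}$, the bound holds with the additional factor $(N\nu_\ell)^{-1}$.*

*Proof. Step 1: graphs.* Draw each word as a path between two ends, with one edge for each flat or noise factor. For each operation $B\circ T$, add a $B$-edge joining the ends of the subpath of $T$. An entry of the word is the sum, over the indices of the inner vertices, of the product of the edge entries.

Call the $B$-edges and noise edges *random*, and consider the graph that they form on all the vertices. By induction, a word is open exactly when its ends lie in different components of this graph. Let $c_0$ count the components that contain no end, and let $e_F$ count the flat edges. Then
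$$e_F=m_B+c_0+h. \tag{5}$$
Indeed, (5) holds for single flat or noise factors. Multiplying two open words lowers $h$ by one and raises $c_0$ by one, and other products change neither. Applying $B\circ$ lowers $h$ by one and raises $m_B$ by one.

*Step 2: cumulants.* Expand the expectation of the product of the random entries into joint cumulants. Write each dilation as the sum of its two off-diagonal blocks. The resulting terms are indexed by a partition of the random edges into groups, together with an orientation of each random edge. By independence, all tails in a group must share one index in $[n]$, and all heads must share one index in $n+[n]$. The cumulant does not depend on these indices.

Consider a group with $k$ edges, of which $g$ are noise edges. Its cumulant vanishes if $k=1$ or $g=1$. Otherwise its modulus is at most
$$2^kk!\,p^{1-k}\sigma_*^g. \tag{6}$$
To see this, replace $\delta/p-1$ by $\delta/p$, which does not change the cumulant. A product of $k'$ of the variables, including $g'$ noise variables, has mean at most $k'!\,p^{1-k'}\sigma_*^{g'}$ in modulus. Now apply the moment-cumulant formula and the identity $\sum_\pi|\pi|!\prod_{I\in\pi}|I|!=2^{k-1}k!$, where $\pi$ ranges over the partitions of $[k]$.

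Let $b_G$ count the groups with $g>0$, let $b_o$ count those with $g$ odd, and let $b_B$ count those with $g=0$. In a nonzero term,
$$d:=m_B-b_B\ge m_B/2,\qquad b_o\le m_G-2b_G.$$
For symmetric noise, $b_o=0$.

*Step 3: the sum over indices.* Identify vertices as the oriented partition prescribes, and merge all classes that contain an end into one root. A term that is inconsistent with the fixed end indices is zero. Let $v$ be the number of remaining vertices. The graph with one edge per group has at most $c_0+1$ components, so $v\le b_G+b_B+c_0+1$. By (5),
$$e_F-v+1\ge h+d-b_G. \tag{7}$$

The flat and noise edges form a connected graph with even degrees. Delete the noise edges, and insert one edge carrying the all-ones matrix for each group with $g$ odd. The degrees remain even. The new graph has $c_*\le b_G-b_o+1$ components, so $f:=c_*+b_o\le b_G+1$.

The all-ones matrix is $N$ times a flat matrix. Apply Lemma A.1, with $\nu_\ell$ in place of $\nu$, to each component. A component without the root costs an extra factor $N$ for the index of one vertex. The sum over indices is therefore at most
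$$N^{b_o+c_*-1}\nu_\ell^{\,e_F+b_o-v+c_*}=(N\nu_\ell)^{f-1}\nu_\ell^{\,e_F-v+1}.$$
Together with (6) and (7), this bounds each term by
$$2^\ell\Big(\prod_{\rm groups}k!\Big)\,\nu_\ell^h\,(\nu_\ell/p)^d\,\theta^{m_G}\,\beta,\qquad \beta=(N\nu_\ell)^{f-1-b_G}(Np)^{b_G-m_G/2}. \tag{8}$$
Both exponents in $\beta$ are nonpositive, and $\beta=1$ if $m_G=0$.

If $m_G>0$, join the paths cyclically and contract the flat edges, obtaining an $m_G$-gon. Let $c$ be the number of its vertex classes under the oriented partition of the noise edges alone. Further identifications and extra edges can only merge components, so $c_*\le c$. Using $N\nu_\ell\ge\ell$, $Np\ge\ell^4$ and $b_o\le m_G-2b_G$, we obtain
$$\beta\le\ell^{\,c-1+b_G-m_G}. \tag{9}$$
If $b_o=0$, this needs only $Np\ge\ell^2$.

*Step 4: the sum over partitions.* Fix the oriented partition of the noise edges. The weight $\prod k!$ counts the ways of ordering each group as a list. Insert the $B$-edges one at a time. Each either starts a new list or takes one of at most $2\ell$ positions in an existing list, and the latter happens $d$ times. Including orientations, the sum of $(\prod k!)(\nu_\ell/p)^d$ is at most
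$$\Big(\prod g!\Big)2^{m_B}\sum_{d\ge m_B/2}\binom{m_B}d\Big(\frac{2\ell\nu_\ell}p\Big)^d\le\Big(\prod g!\Big)(4\theta)^{m_B}.$$

It remains to sum over the noise edges. Let $\Lambda$ be an $\ell\times\ell$ matrix of i.i.d. entries distributed as $\mathrm{Gamma}(\ell,1)/\ell-1$. Their cumulants of order $g\ge2$ are $(g-1)!\,\ell^{1-g}$. The same cumulant expansion gives
$$\sum_{\text{oriented partitions}}\Big(\prod(g-1)!\Big)\ell^{\,c-1+b_G-m_G}=\ell^{-1}\mathbb E\operatorname{tr}(\Lambda+\Lambda^\top)^{m_G}\le2^{m_G}\mathbb E\|\Lambda\|^{m_G}.$$
For $|u|\le\ell/2$ we have $\log\mathbb Ee^{u\Lambda_{11}}\le u^2/\ell$. Hence $\mathbb P(x^\top\Lambda y>z)\le e^{\ell/4-z\ell/2}$ for unit vectors $x,y$. A union bound over two $1/4$-nets gives $\mathbb P(\|\Lambda\|>2z)\le81^\ell e^{\ell/4-z\ell/2}$, so $\mathbb E\|\Lambda\|^{m_G}\le C^\ell$. Since $\prod g\le2^\ell$, the first assertion follows.

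*Step 5: circular words.* Here $m_G$ is even and positive. If some group has $g\ge3$, then $b_G-m_G/2\le-1$.

Otherwise every group containing noise has $g=2$. The first two moments of $E_{11}+\mathrm i\sigma\Xi_{11}$ vanish, so in a nonzero term each such group has one noise edge from each word. Suppose that $c_*=b_G+1$. Then these groups join the $c_*$ components into a tree. The path of $T_1$ is a closed walk from the root that crosses every edge of this tree exactly once, which is impossible. Hence $f-1-b_G\le-1$.

In both cases, since $Np\ge N\nu_\ell$, the bound (9) holds with the additional factor $\ell^4/(N\nu_\ell)$. The factor $\ell^4$ is absorbed into $C^\ell$. ∎

**Lemma A.3.** *Let $X$ be a combination of mass $w$ of words of degree $m\ge1$.*

(a) *If $m\le L$, then $\mathbb P\{\|X\|>w(C\theta)^m\}\le N^{-20}$.*

(b) *If $m\le3L$ and the words are open, then $\mathbb E|X_{ij}|\le w\nu(C\theta)^m$.*

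(c) *If $m\le 3L$ and the words are open and circular, then $\mathbb E|X_{ij}|\le w\sqrt{\nu/N}\,(C\theta)^m$.*

*Proof.* For (a), take $q=\lceil L/m\rceil$, so that $2L\le2qm\le4L$. For a word $T$, Lemma A.2 gives
$$\mathbb E\|T\|^{2q}\le\mathbb E\operatorname{tr}(TT^*)^q\le N(C\theta)^{2qm}.$$
Use $N\le e^L$ and the inequalities of Minkowski and Markov, enlarging $C$ by the factor $e^{11}$. For (b) and (c), apply Lemma A.2 to $T_{ij}\overline{T_{ij}}$ and use $\nu_{2m}\le2m\nu$. ∎

Suppose that the noise factors in (b) all equal $G(s)$, and that the rest of $X=X(s)$ does not depend on $s$. Substituting $G(s)=G(0)+(s/\bar\sigma)\{G(\bar\sigma)-G(0)\}$ and expanding costs a factor $4^m$. This gives
$$\mathbb E\sup_{|s|\le3\bar\sigma}|X(s)_{ij}|\le w\nu(C\theta)^m. \tag{10}$$

### A.2 Expansion of the First-Order Condition

We use the classical resolvent expansion of spectral projections (Kato, 1966; see also Xia, 2021). Let $Q$ contain the $2r$ eigenvectors of the dilation $M$ with nonzero eigenvalues. Its rows have norm at most $\sqrt\nu$. On the circle $|z|=\rho$ and the lines $\operatorname{Re}z=\pm\rho$,
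$$(z-M)^{-1}=z^{-1}\{I+F(z)\},\qquad F(z)=Q\operatorname{diag}\Big(\frac\lambda{z-\lambda}\Big)Q^\top,$$
where $\lambda$ runs over the nonzero eigenvalues. Since $|z-\lambda|\ge|\lambda|/2$, the matrix $F(z)/2$ is flat.

For complex $W$ with $\|W\|<1$, let $\Pi_\pm(W)$ be the spectral projections of $M+W$ for $\pm\operatorname{Re}z>\rho$. Put $\Pi=\Pi_++\Pi_-$. The rest of the spectrum lies in the unit disc. We claim that
$$\begin{aligned}\Pi_\pm(W)&=\Pi_\pm(0)+\sum_{k\ge1}\rho^{-k}\mathcal A_k^\pm(W),\\ (M+W)\Pi(W)-M&=\mathcal PW+\sum_{k\ge2}\rho^{1-k}\mathcal A_k(W).\end{aligned} \tag{11}$$
Here $\mathcal PW=W-(I-QQ^\top)W(I-QQ^\top)$, which agrees with the tangent projection on dilations. Each of $\mathcal A_k,\mathcal A_k^\pm$ is a combination, of mass $C^k$, of products that contain $k$ factors $W$ and at least one flat factor.

To prove (11), write
$$(z-M-W)^{-1}=\sum_{k\ge0}z^{-k-1}(I+F(z))\{W(I+F(z))\}^k.$$
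For $\Pi_\pm(W)-\Pi_\pm(0)$, integrate the terms with $k\ge1$ along the two lines. The terms without $F$ integrate to zero, and $\int|z|^{-k-1}|dz|\le\pi\rho^{-k}$. The left side of the second formula equals
$$W-\frac1{2\pi\mathrm i}\oint_{|z|=\rho}z(z-M-W)^{-1}dz.$$
In this integral, the term $k=0$ vanishes and the term $k=1$ is $(I-QQ^\top)W(I-QQ^\top)$. For $k\ge2$, the terms without $F$ vanish. This proves the claim.

For $|\tau|\le2$, define
$$\Psi_\tau(W)=(M+W)\Pi(W)-M-\tau\{\Pi_+(W)-\Pi_-(W)\}.$$
By (11), $\Psi_\tau$ and $\Pi$ are holomorphic on $\|W\|<1$, with $\|\Psi_\tau\|\le C$ and $\|\Pi\|\le2$. For real $\tau$ and a real dilation $W$, the matrix $M+\Psi_\tau(W)$ is an odd function of $M+W$, and hence a real dilation. For $\tau\in[1,2]$, it is obtained by soft-thresholding the singular values of $M+W$ at $\tau$.

The first-order condition for (3) leads to the equation $W=G(s)-B\circ\Psi_\tau(W)$. We solve
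$$W(t)=tG(s)-tB\circ\Psi_\tau(W(t)) \tag{12}$$
as a formal power series $W(t)=\sum_{m\ge1}t^mW_m$. Write
$$\Psi_\tau(W(t))=\sum_{m\ge0}t^m\Delta_m,\qquad \Pi(W(t))=\sum_{m\ge0}t^m\Pi_m,\qquad \Delta(\tau,s)=\sum_{m\le L}\Delta_m .$$
The recursion $W_m=1\{m=1\}G(s)-B\circ\Delta_{m-1}$ and (11) give the following facts by induction.

- For $m\ge1$, the matrices $W_m,\Delta_m,\Pi_m$ are combinations of words of degree $m$. The words in $\Delta_m$ and $\Pi_m$ are open.
- The masses are at most $C^m$, $C^m$ and $C^m/\rho$, respectively. Indeed, even with $\rho$ replaced by 1 in (11), the masses of the $W_m$ are dominated by the coefficients of the solution of $w=t+Ct/(1-Cw)$ with $w(0)=0$. This solution is analytic near zero.
- $\Delta_m$ is a polynomial of degree at most $m+1$ in $\tau$ and $m$ in $s$. Its coefficients are real dilations.

At $\tau=0$, every word contains a noise factor. Separating the terms that use some $\mathcal A_k$ gives
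$$\Delta(0,s)=\sum_{k<L}(-\mathcal K)^k\mathcal PG(s)+\mathcal R(s),\qquad \mathcal KX=\mathcal P(B\circ\mathcal PX). \tag{13}$$
The part of $\mathcal R(s)$ of degree $m$ is a combination of open words with mass $C^m/\rho$.

### A.3 The Adjusted Hessian and the Accuracy of the Expansion

Fix a grid point $(\tau,s)$ and put $R=e^{30}$. Choose $\theta$ so small that $C\theta R\le1/4$ for the constants $C$ that occur below. We apply Lemma A.3(a) at most $N^3$ times over the whole grid, so all the resulting bounds hold together with probability tending to one.

The truncation $W^\circ(t)=\sum_{m\le L}t^mW_m$ has norm at most $1/3$ on $|t|\le R$. Also $\|G(s)\|\le C\theta$. The residual
$$\mathcal E(t)=W^\circ(t)-tG(s)+tB\circ\Psi_\tau(W^\circ(t))$$
is holomorphic on this disc and is $O(t^{L+1})$ by (12). Since $|B_{ij}|\le N$, its Frobenius norm is at most $N^2$. We now use Schwarz's lemma for $\mathcal E$, Cauchy's estimates for $\Psi_\tau(W^\circ(t))$ and $\Pi(W^\circ(t))$, and $R^{-L}\le N^{-30}$. With $W^\circ=W^\circ(1)$, they give
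$$\|\mathcal E(1)\|_F,\quad \|\Psi_\tau(W^\circ)-\Delta(\tau,s)\|_F,\quad \Big\|\Pi(W^\circ)-\sum_{m\le L}\Pi_m\Big\|_F\ \le\ N^{-28}. \tag{14}$$
Let $Z^\circ=M+\Psi_\tau(W^\circ)$. As an $n\times n$ matrix it has rank $r$. Denote its singular vectors by $U^\circ,V^\circ$ and its tangent space by $\mathcal T^\circ$.

**Lemma A.4.** *With probability tending to one, at every grid point, $\|H\|_F\le2N^4\|\mathcal P_\Omega H\|_F$ for all $H\in\mathcal T^\circ$.*

*Proof.* The matrix $P_t=\Pi(W^\circ(t))$ is symmetric and idempotent. On $N\times N$ matrices, define
$$\mathcal H_t\xi=\xi+\tfrac12P_t(\xi+\xi^\top)P_t+t\{B\circ(\xi P_t+P_t\xi^\top)\}P_t .$$
At $t=1$ this is the Lagrange-adjusted Hessian. Indeed, if $\xi$ has off-diagonal blocks $xV^{\circ\top}$ and $yU^{\circ\top}$ and zero diagonal blocks, then $\langle\xi,\mathcal H_1\xi\rangle$ equals (4) at $(U^\circ,V^\circ)$.

The sum of the first two terms of $\mathcal H_t$ has the explicit inverse $\mathcal S_t\eta=\eta-\frac14P_t(\eta+\eta^\top)P_t$. For the flat matrix $F=\nu e_ie_j^\top$, the equation $\mathcal H_t\xi=F$ therefore reads
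$$\xi=\mathcal S_t\big[F-t\{B\circ(\xi P_t+P_t\xi^\top)\}P_t\big].$$
Solve it as a formal power series. For $m\le L$, the coefficient $\xi_m$ is a combination of open words of degree $m$. Its mass is at most $C^{m+1}$, because the recursion is linear and the masses of the $\Pi_m$ grow at most geometrically.

By Lemma A.3(a), the truncation $\xi^\circ(t)=\sum_{m\le L}t^m\xi_m$ has norm at most 3 on $|t|\le R$. The function $\mathcal H_t\xi^\circ(t)-F$ is $O(t^{L+1})$ and has Frobenius norm at most $N^2$ on this disc. Schwarz's lemma gives $\|\mathcal H_1\xi^\circ(1)-F\|_F\le N^{-28}$.

Let $\mathcal X$ be the linear map that sends each $e_ie_j^\top$ to the corresponding $\xi^\circ(1)/\nu$. Since $\nu\ge1/N$, in the operator norm induced by $\|\cdot\|_F$ we have $\|\mathcal X\|\le3N^{5/2}$ and $\|\mathcal H_1\mathcal X-I\|\le1/2$. Hence $\mathcal H_1$ is invertible and $\|\mathcal H_1^{-1}\|\le N^3$.

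For the dilation of $H\in\mathcal T^\circ$, take $\xi=HP_1-\frac12P_1HP_1$. This is the representative on which the Lagrange penalty vanishes. It satisfies $\xi P_1=\xi$ and $\xi+\xi^\top=H$, so
$$\mathcal H_1\xi=(H+B\circ H)P_1=p^{-1}(\mathcal P_\Omega H)P_1 .$$
Therefore $\|H\|_F\le2\|\xi\|_F\le2N^3p^{-1}\|\mathcal P_\Omega H\|_F$, and $p^{-1}\le N$. ∎

The next lemma passes from an approximate stationary point to the convex solution, in the manner of Candès and Plan (2010) and Chen et al. (2020).

**Lemma A.5.** *With probability tending to one, $\|Z(\tau,s)-Z^\circ\|_F\le144N^{-20}$ at every grid point, and*
$$\sup_{s\in\mathbb C,\ |s|\le3\bar\sigma}\|\widetilde Z(0,s)-M-\Delta(0,s)\|_F\le N^{-12}. \tag{15}$$

*Proof.* We work with $n\times n$ matrices. Soft-thresholding gives
$$D:=M+W^\circ-Z^\circ=\tau U^\circ V^{\circ\top}+D_0,\qquad D_0\perp\mathcal T^\circ,\quad\|D_0\|\le1/3 .$$
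The gradient at $Z^\circ$ of the quadratic part of (3) is $-D+\mathcal E(1)$. Put $H=Z(\tau,s)-Z^\circ$, and let $H^\perp$ be its component orthogonal to $\mathcal T^\circ$. The subgradient inequality for the nuclear norm gives
$$\|Z^\circ+H\|_*\ge\|Z^\circ\|_*+\langle U^\circ V^{\circ\top},H\rangle+\|H^\perp\|_*.$$
Comparing the two objective values, we get
$$\tfrac12\|\mathcal P_\Omega H\|_F^2+\tfrac23\|H^\perp\|_*\le N^{-28}\|H\|_F+n^{-50}.$$
We may assume that $\|H\|_F\ge N^{-20}$. Then $\|\mathcal P_\Omega H\|_F^2+\|H^\perp\|_F\le4N^{-28}\|H\|_F$. Applying Lemma A.4 to $H-H^\perp$ gives
$$\|H\|_F\le3N^4\big(\|\mathcal P_\Omega H\|_F+\|H^\perp\|_F\big)\le6N^{-10}\|H\|_F^{1/2}+\tfrac12\|H\|_F.$$
This proves the first assertion.

By (14), $Z(\tau,s)$ is within $N^{-19}$ of $M+\Delta(\tau,s)$ on the grid. Interpolation reproduces the polynomial $M+\Delta(\tau,s)$ exactly. For $J+1$ equally spaced nodes on a unit interval, and a point within distance $x$ of every node, the absolute values of the Lagrange weights sum to at most
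$$\sum_{a=0}^J\frac{(xJ)^J}{a!(J-a)!}\le(2ex)^J.$$
Take $x=2$ for $\tau$ and $x=4$ for $s/\bar\sigma$. The error is amplified by at most $(32e^2)^J\le e^{12}N^6$, which gives (15). ∎

### A.4 Proofs of Theorems 2.1 and 2.2

*Proof of Theorem 2.1. Step 1: the noise level.* Write
$$\psi(s)=|\Omega|^{-1}\sum_\Omega(E_{ij}+s\Xi_{ij})^2+\psi_1(s),$$
and abbreviate the dilation $\Delta(0,s)$ to $\Delta$. By (10), $\sup_{|s|\le3\bar\sigma}\|\Delta\|_F=O_p(N)$. Hence (15) gives, uniformly on this disc,
$$\psi_1(s)=\frac p{2|\Omega|}\operatorname{tr}\big[\Delta\{\Delta+B\circ\Delta-2G(s)\}\big]+O_p(\sigma^2N^{-9}).$$
The matrix inside the trace consists of open words of degrees $m\le2L+1$, with mass $C^m$ in degree $m$. At $s=\mathrm i\sigma$ these words are circular. Since $|\Omega|/(n^2p)\overset p\to1$ and $\sigma^2\asymp p/n$, inequality (10) and Lemma A.3(c) yield
$$\sup_{|s|\le3\bar\sigma}|\psi_1(s)|=O_p(\sigma^2\nu/p)=o_p(\sigma^2),\qquad \psi_1(\mathrm i\sigma)=O_p\big(\sigma^2/\sqrt{n\nu}\big).$$
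Cauchy's estimate then gives $\sup_{|s|\le2\bar\sigma}|\psi_1'(s)|=o_p(\sigma)$.

For real $u$,
$$\operatorname{Re}\psi(\mathrm iu)=|\Omega|^{-1}\sum_\Omega E_{ij}^2-u^2+\operatorname{Re}\psi_1(\mathrm iu),$$
and the first term is $\sigma^2\{1+O_p((n^2p)^{-1/2})\}$. With probability tending to one, this function changes sign on $[0,2\bar\sigma]$. All its roots there equal $\sigma\{1+o_p(1)\}$. Comparing its values at $\hat\sigma$ and $\sigma$, we obtain
$$(\hat\sigma-\sigma)\{\hat\sigma+\sigma+o_p(\sigma)\}=\operatorname{Re}\psi(\mathrm i\sigma)=O_p\big(\sigma^2/\sqrt{n\nu}\big).$$
Thus
$$\hat\sigma/\sigma\overset p\to1,\qquad |\hat\sigma-\sigma|=O_p\big(\sigma/\sqrt{n\nu}\big). \tag{16}$$

*Step 2: the nonlinear part.* By Lemma A.3(c),
$$\langle A,\mathcal R(\mathrm i\sigma)\rangle=O_p\big(\|A\|_1\sqrt{\nu/n}/\rho\big).$$
By (10) and Cauchy's estimate, the derivative of $\langle A,\mathcal R(s)\rangle$ is $O_p(\|A\|_1\nu/(\rho\sigma))$ uniformly on $|s|\le2\bar\sigma$. In view of (16), the displayed bound also holds at $\mathrm i\hat\sigma$. Since $n^{-1/2}\asymp\sigma/\sqrt p$, this term and the error in (15) together contribute $(\sigma/\sqrt p)\,O_p(\epsilon_n\sqrt\nu\|A\|_1)$.

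*Step 3: the linear part.* The operators $\mathcal K$ and $\mathcal P$ are real and self-adjoint, and $\operatorname{Re}G(\mathrm i\hat\sigma)=p^{-1}\mathcal P_\Omega E$. The first term of (13) therefore contributes
$$p^{-1}\langle\mathcal PA+A',\mathcal P_\Omega E\rangle,\qquad A'=\sum_{1\le k<L}(-\mathcal K)^k\mathcal PA .$$

As in Candès and Recht (2009), $\mathcal K$ is a sum of independent centered self-adjoint operators. Each has norm at most $b=2\nu/p$, and the sum of their second moments has norm at most $b$. The matrix Bernstein inequality (Tropp, 2012) gives
$$\mathbb P(\|\mathcal K\|>x)\le2n^2\exp\{-x^2/(2b+2bx/3)\}.$$
So $\|\mathcal K\|\le1/2$ with probability tending to one. On this event, the variance of $p^{-1}\langle A',\mathcal P_\Omega E\rangle$ given $\Omega$ is
$$\frac{\sigma^2}p\langle A',(I+\mathcal K)A'\rangle\le\frac{6\sigma^2}p\|\mathcal KA\|_F^2.$$
By independence, $\mathbb E\|\mathcal KA\|_F^2\le p^{-1}\sum_{ij}(\mathcal PA)_{ij}^2\omega_{ij}\le(2\nu/p)\|\mathcal PA\|_F^2$. This proves the linear representation.

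*Step 4: the projection.* At $(\tau,s)=(1,0)$, the nonzero singular values of $Z^\circ$ are at least $2\rho-2$. By Lemma A.5, exactly $r$ singular values of $Z(1,0)$ exceed 1. Let $\widehat\Pi$ be the corresponding spectral projection of its dilation. The Davis–Kahan theorem and (14) give
$$\|\widehat\Pi-QQ^\top-X\|_F\le N^{-19},\qquad X=\sum_{1\le m\le L}\Pi_m .$$
Lemma A.3(b), applied to each degree of $X^\top X$, gives $\mathbb E\|Xe_i\|^2\lesssim\nu/\rho^2$. Finally,
$$\|(\widehat{\mathcal P}-\mathcal P)(e_ie_j^\top)\|_F\le\|(\widehat\Pi-QQ^\top)e_i\|+\|(\widehat\Pi-QQ^\top)e_{n+j}\|.$$
Multiplying by $|A_{ij}|$ and summing proves the last assertion. ∎

*Proof of Theorem 2.2 and Corollary 2.2.1.* Fix a unit vector $w\in\mathbb R^k$ and put $A=\sum_a(\Sigma^{-1/2}w)_aA_a$. Then $\|\mathcal PA\|_F=1$ and $\epsilon_n\sqrt\nu\|A\|_1\to0$. By Theorem 2.1,
$$\frac{\sqrt p}\sigma\langle A,\widehat M-M\rangle=\sum_{ij}\frac{\delta_{ij}E_{ij}}{\sigma\sqrt p}(\mathcal PA)_{ij}+o_p(1).$$
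The summands are independent and centered, with total variance one. Since $|(\mathcal PA)_{ij}|\le\sqrt{\omega_{ij}}\le\sqrt{2\nu}$, their third absolute moments sum to $O(\sqrt{\nu/p})=o(1)$. Lyapunov's theorem, the Cramér–Wold device and (16) give the normal limit.

Theorem 2.1 also gives $w^\top\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}w=\|\widehat{\mathcal P}A\|_F^2\overset p\to1$. Polarization yields the second assertion. The corollary is the case $k=1$, $A_1=e_ie_j^\top$. ∎

### A.5 Proof of Theorem 3.1

Let $\Phi$ be the standard normal distribution function. Put $q=2\Phi(-S_0)$, $\eta=q^{-1/2}$ and $\alpha=S_0\sigma/\sqrt{np}$. Consider the matrices
$$M=\alpha\,(\varepsilon,1,\dots,1)^\top(\eta,b_2,\dots,b_n),\qquad \varepsilon,b_j\in\{-1,1\}.$$
They are $\eta^2$-incoherent, with $\mathsf S\to S_0$, $\omega_{11}\ge1/n$ and $n\omega_{11}\to1+\eta^2$. Convergence along every sequence implies uniform convergence over this family. So if an estimator as in the theorem existed, its sign would equal $\varepsilon$ with probability tending to
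$$\Phi\big(S_0\eta/\sqrt{1+\eta^2}\big)=\Phi\big(S_0/\sqrt{1+q}\big). \tag{17}$$
This remains true when $\varepsilon$ and the $b_j$ are independent uniform signs.

Condition on $\Omega$. For $j\ge2$, let $m_j$ be the number of observed entries in rows $2,\dots,n$ of column $j$. Their two possible laws, for $b_j=\pm1$, have a common part of mass $q_j=2\Phi(-\alpha\sqrt{m_j}/\sigma)$. We may therefore generate these entries with a coin that is independent of $b_j$ and selects the common part with probability $q_j$. Reveal all the coins, and reveal $b_j$ whenever the common part is not selected. This can only help in estimating $\varepsilon$.

In an unrevealed column, $b_j$ remains uniform, so $Y_{1j}$ has the same law for both values of $\varepsilon$. Let $m$ be the number of revealed columns with $\delta_{1j}=1$. The only informative observations are these $m$ Gaussian variables and possibly $Y_{11}$. By concavity, any rule finds $\varepsilon$ with probability at most
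$$\mathbb E\,\Phi\big(\alpha\sqrt{m+\eta^2}/\sigma\big)\le\Phi\big(\alpha\sqrt{\mathbb Em+\eta^2}/\sigma\big).$$
Now $\mathbb Em=(n-1)p(1-\mathbb Eq_2)$, and $\mathbb Eq_2\to q$ because $m_2/(np)\overset p\to1$. The bound therefore tends to $\Phi(S_0\sqrt{1-q})$. This contradicts (17), since $1-q<1/(1+q)$. ∎
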